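\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\E{{\mathbb E}}\def\PP{{\mathbb P}}\def\one{{\mathbf 1}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}\def\cS{{\mathcal S}}\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

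\title[Subexponential complexity of electronic dynamics]{Subexponential complexity of the $N$-body Schr\"odinger evolution equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We break the curse of dimensionality for the time-dependent electronic Schr\"odinger equation with exact Coulomb interaction and moving point nuclei. Consider any molecule with separated nuclei of bounded charge and speed, started from a localized Slater determinant of bounded energy per electron. A randomized classical algorithm computes the whole $N$-electron wavefunction, to any fixed $L^2$ accuracy and on any fixed time interval, in $\exp(O(N^{2/3}\log^C N))$ operations. For clamped nuclei the cost stays subexponential up to times $N^{1/9-o(1)}$. A sparse grid, or any other fixed linear space, needs dimension at least of order $2^N$ for this task, and the exponent $2/3$ is optimal among tensor formats that subdivide space. The method adds a weak dissipation along the faces of a random octree. The resulting error is controlled by the mean energy alone, and the damped evolution has low rank because it is analytic in a coupling parameter.
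\end{abstract}

\maketitle

\section{Introduction}

We study how the cost of solving
\begin{equation}\label{eq:main}
\begin{cases}
i\partial_t u=H_N(t)u, & t\in I_T:=[0,T],\quad x=(x_1,\dots,x_N)\in(\R^3)^N,\\
u(0)=u_0,
\end{cases}
\end{equation}
grows with the number $N$ of electrons, where
\begin{equation}\label{eq:ham}
H_N(t)=-\frac12\sum_{j=1}^N\Delta_j-\sum_{j=1}^N\sum_{\mu=1}^M\frac{Z_\mu}{|x_j-a_\mu(t)|}+\sum_{j<k}\frac1{|x_j-x_k|}.
\end{equation}

In chemistry, \eqref{eq:main} is the first-principles model for the electrons of a molecule whose nuclei, of charges $Z_\mu$, follow given paths $a_\mu(t)$. Its mathematical well-posedness was established by Yajima \cite{Yajima}.

Numerically, the obstacle is the dimension $3N$. At a fixed accuracy, a direct discretization has a cost at least exponential in $N$. This \emph{curse of dimensionality} is the reason for the use of reduced models, and it is a standard motivation for quantum simulation \cite{Kassal}. The purpose of this paper is to prove that exponential cost can be avoided on a classical computer, with no change to the model.

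\subsection{Sparse grids and low-rank approximation}

Yserentant \cite{Y04,Y10} found that eigenfunctions of \eqref{eq:ham} have mixed derivatives of high order. They can therefore be approximated on sparse grids at a rate independent of $N$; see \cite{GH} for a recent account. Meng and Zhou \cite{MZ}, whose paper is our starting point, carried this over to \eqref{eq:main}. For $T\lesssim(N\sum_\mu Z_\mu+N^2)^{-2-}$ they propagate mixed regularity and bound the error of a hyperbolic cross truncation. These results concern the rate as the accuracy improves with $N$ fixed. They leave the exponential dependence on $N$ in place, and by Proposition~\ref{prop:lower} no fixed linear space can remove it.

Hierarchical tensors \cite{HK,Grasedyck}, also called tree tensor networks, are a nonlinear alternative. There are time integrators whose ranks are controlled by the best approximation ranks of the solution \cite{BJSV}, but this leaves open how large those ranks are. On lattices with bounded short-range interactions, the logarithm of the rank across a cut is essentially bounded by time multiplied by area \cite{Osborne,MS}, with the sharp dependence on the accuracy found in \cite{MKVK}. For lattice models, expectation values can also be computed in polynomial time at short times or weak coupling \cite{WA,ZMT,HWW}. In the continuum, propagation bounds are known for regularized interactions \cite{GNRS} and in one dimension \cite{LLS}.

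None of these results covers \eqref{eq:main}. On a mesh of width $h$, a cut through a bulk molecule crosses $N^{2/3}h^{-2}$ bonds of strength $h^{-2}$, so the lattice bounds exceed $N$ as soon as $h<N^{-1/12}$. The Coulomb interaction is singular and not summable. Moreover, the basic a priori bound that is uniform in $N$ is the bound on the mean energy per electron, and it allows all the energy to gather at one cut.

\subsection{Subexponential approximation of \texorpdfstring{\eqref{eq:main}}{(1.1)}}

Our main result, Theorem~\ref{th:main}, produces $\widetilde u$ with $\sup_{t\le T}\|u(t)-\widetilde u(t)\|_{L^2}\le\eps$ in
\begin{equation}\label{eq:cost}
\exp\Big(C\,T^3N^{2/3}\eps^{-4/3}\log^C(NT/\eps)\Big)
\end{equation}
operations. The error is that of the full wavefunction, so it controls every bounded observable. We assume no spectral gap, weak coupling or short time, and the molecule may have any shape. To our knowledge this is the first bound of the form $e^{o(N)}$ for \eqref{eq:main}. It is an asymptotic statement: we make no claim of practical efficiency, and \eqref{eq:cost} gives no gain for $\eps\le N^{-1/4}$.

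The proof has three ingredients. Take $T$ and $\eps$ of order one, and let $L\approx N^{1/3}$.
\begin{enumerate}
\item \emph{Weak damping on a random octree.} We divide space along randomly shifted and randomly bent faces. We replace the kinetic coupling across the faces by an imaginary penalty and add a small dissipation near them. The squared error is a quadratic form in the undamped solution, and its average over the octree is controlled by the mean energy.
\item \emph{Analyticity.} For each cut, the damped generator is the value at $z=1$ of an analytic family that is dissipative up to a constant for $|z|\le1+\eta$, with $\eta\approx L^{-2}$, and that decouples the two sides at $z=0$. Hence only about $L^2$ orders of the Dyson series matter, whatever the norm of the coupling.
\item \emph{Rounded charges.} The Coulomb energy across a cut can be of order $N$, which is too large for (2). We give each side rounded values of the smeared charges of the other side. Only the rounding errors and the changes of the rounded values then count as couplings.
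\end{enumerate}

Several tools come from elsewhere. Absorbing transmission conditions and imaginary penalties are used for the Helmholtz equation \cite{Despres,FW}, and artificial dissipation has been used to limit tensor ranks in computations \cite{RKP}. The idea that a mean number of interactions can replace a worst-case number was suggested by quantum Las Vegas query complexity \cite{BY,BJY}. Randomly shifted dissections are due to Arora \cite{Arora}. The splitting of the Coulomb kernel is in the spirit of \cite{GR,BM}, and the energy estimate uses Onsager's positivity argument \cite{Onsager}. Ranks are truncated by the soft thresholding of Bachmayr and Schneider \cite{BS}.

\medskip
{\bf Organisation of the paper.}
Section~\ref{sec:results} contains the main theorem and two lower bounds. Section~\ref{sec:prelim} gives a priori estimates uniform in $N$ and passes to a fine grid. The damped equation is introduced and compared with \eqref{eq:main} in Section~\ref{sec:damped}. Its ranks are bounded in Section~\ref{sec:rank}. Section~\ref{sec:scheme} describes the algorithm and proves the main theorem.

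\section{Set-up and main results}\label{sec:results}

\subsection{Notations}

Positive constants $C,c$ depend only on the number $A$ in Assumption~\ref{ass}, and $a\lesssim b$ means $a\le Cb$. The construction depends on one parameter $L$. It is a power of $8$, larger than a constant depending on $A$, with
\begin{equation}\label{eq:L}
L^3\ge NT^3,\qquad T\ge1 .
\end{equation}
We put
\[
\lambda=\log L,\qquad D=L^{1/3},\qquad\delta=L^{-20},\qquad h=L^{-C_0},\qquad R=L^{C_0},
\]
where the integer $C_0=C_0(A)\ge21$ is fixed in Lemma~\ref{lem:ref}. We write $a\lessapprox b$ for $a\le C\lambda^Cb$. A number is dyadic if it is an integer power of $2$. Inequalities between operators are inequalities of quadratic forms, and $\re G=(G+G^*)/2$.

\subsection{Function spaces}\label{sec:spaces}

Let $\cH=\bigwedge^NL^2(\R^3;\C^2)$, with norm $\|\cdot\|$. Let $\Gamma\subset h\Z^3$ be finite. The normalized indicator functions of the cells $x+[0,h)^3$, $x\in\Gamma$, with either spin $s$, are orthonormal orbitals. Their Slater determinants span a subspace $\cH_\Gamma\subset\cH$. We denote the annihilation operators of these orbitals by $c_{xs}$, and put
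\[
n_x=\sum_sc_{xs}^*c_{xs},\qquad n(S)=\sum_{x\in S\cap\Gamma}n_x.
\]
An ordering of $\Gamma$ identifies $\cH_\Gamma$ with the $N$-particle subspace of $\cF(\Gamma)=\bigotimes_{x\in\Gamma}\C^4$. Each $c_{xs}$ is then a tensor product of one-site operators (the Jordan--Wigner transformation).

A \emph{dimension tree} is a tree of sets $\Gamma_q\subset\Gamma$ with root $\Gamma$, in which every node that is not a leaf is the disjoint union of eight children. We order $\Gamma$ so that each $\Gamma_q$ is an interval. Let $\rank_qv$ be the rank of $v$ as an element of $\cF(\Gamma_q)\otimes\cF(\Gamma\setminus\Gamma_q)$.

Suppose that $\rank_qv\le r$ for all $q$ and that $v$ has at most $n$ electrons in each leaf. Then $v$ can be stored in the \emph{hierarchical format} with $(r|\Gamma|^n)^{O(1)}$ numbers. The following operations have cost polynomial in this size \cite{HK,Grasedyck}: sums, inner products, application of a tensor product of leaf operators, the singular value decomposition at a node, and reduction of a representation to its exact ranks.

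\subsection{Subexponential complexity}

\begin{assumption}\label{ass}
For some $A\ge1$ the following conditions hold.
\begin{enumerate}
\item \emph{(Nuclei)} $M\le AN$, $0<Z_\mu\le A$, and $|a_\mu(t)-a_\nu(t)|\ge1/A$ for $\mu\ne\nu$. The paths are Lipschitz, and $\vartheta(t):=\max_\mu|\dot a_\mu(t)|$ satisfies $\vartheta\le A$ and $\int_0^T\vartheta\,dt\le A$.
\item \emph{(Localized datum)} $u_0=\phi_1\wedge\dots\wedge\phi_N$, where the $\phi_j$ are orthonormal and $\|e^{|\cdot-y_j|/A}\phi_j\|_{H^1}\le A$. The centres satisfy $|y_j|\le AN^A$, and each unit ball contains at most $A$ of them.
\item \emph{(Extensive energy)} $\langle u_0,H_N(0)u_0\rangle+\sum_{\mu<\nu}Z_\mu Z_\nu|a_\mu(0)-a_\nu(0)|^{-1}\le AN$.
\end{enumerate}
\end{assumption}

For a fixed $T$, the bound on $\int\vartheta$ follows from the bound on $\vartheta$ after increasing $A$. For clamped nuclei it holds for all $T$.

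\begin{remark}[Neutral atoms]\label{rem:neutral}
If exactly $Z_\mu$ of the centres equal $a_\mu(0)$ for each $\mu$, and $N=\sum Z_\mu$, then (3) follows from (1) and (2) with a larger constant. Indeed, let $\varrho=\sum|\phi_j|^2$, and let $\nu$ be the nuclear charge spread uniformly over balls of radius $1/(2A)$. By Newton's theorem and the sign of the exchange energy, the left side of (3) is at most $CN+C\|\varrho-\nu\|_{\dot H^{-1}}^2$. By Poincar\'e's inequality,
\[
\Big|\int(\varrho-\nu)f\Big|\lesssim\sum_j\|e^{-c|\cdot-y_j|}\nabla f\|_{L^2}\lesssim\sqrt N\,\|\nabla f\|_{L^2}.
\]
\end{remark}

By $u$ we mean the unique solution of \eqref{eq:main} in $L^\infty(I_T,H^1)$; see Lemma~\ref{lem:energy}. By the Sobolev embedding it is the solution of \cite{Yajima,MZ}. The algorithm is given the $Z_\mu$ and $y_j$. We count one operation for an arithmetic operation or elementary function on real numbers, for a uniform random number, for a value $a_\mu(t)$, and for the integral of an orbital over a cube. A singular value decomposition has polynomial cost.

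\begin{theorem}[Subexponential complexity]\label{th:main}
For each $A$ there are a constant $C$ and a randomized classical algorithm with the following property. Let $N\ge2$, $T\ge1$, $0<\eps\le1/2$, and let Assumption~\ref{ass} hold. The algorithm uses at most
\[
\exp\Big(C\,T^3N^{2/3}\eps^{-4/3}\log^C(NT/\eps)\Big)
\]
operations. With probability at least $3/4$ it returns a dimension tree and a piecewise constant function $\widetilde u:I_T\to\cH_\Gamma$, in the hierarchical format, such that
\[
\sup_{t\in I_T}\|u(t)-\widetilde u(t)\|\le\eps .
\]
\end{theorem}

The operations of Section~\ref{sec:spaces} then give, at a cost of the same form, the normalized reduced density matrices of any fixed order with error $O(\eps)$ in trace norm. They also give samples of $|u(t)|^2$ with error $O(\eps)$ in total variation.

\subsection{Lower bounds}

The next proposition is elementary. It shows that linear methods cannot reach \eqref{eq:cost}, and that the exponent $2/3$ is sharp for the format we use. It is not a lower bound for all algorithms.

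\begin{proposition}\label{prop:lower}
The following statements hold for clamped protons and data satisfying Assumption~\ref{ass} with an absolute constant $A$.
\begin{enumerate}
\item For each $N$ there is a molecule such that every subspace of $\cH$ lying within distance $\eps$ of $u(T)$ for all such data has dimension at least $(1-\eps^2)2^N$.
\item For each large $N=2n^3$ there are a molecule and a datum $u_0$ with the following property. Let $\Omega\subset\R^3$ carry between $1/100$ and $99/100$ of the density of $u_0$. Then every $v$ with $\|v-u_0\|\le1/2$ has rank at least $\exp(cN^{2/3})$ with respect to the Fock spaces over $\Omega$ and $\Omega^c$.
\end{enumerate}
\end{proposition}

A set as in (2) occurs in every octree in which no leaf carries more than half of the density.

\begin{proof}
(1) Place the protons at points of $\Z^3$. Give each of them one electron, in one of two orthonormal smooth orbitals supported within distance $1/2$. By Remark~\ref{rem:neutral} this yields $2^N$ admissible orthonormal data. The solutions remain orthonormal, so the orthogonal projection onto the subspace has trace at least $(1-\eps^2)2^N$.

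(2) Put protons and centres on $\{1,\dots,n\}^3$, with spin up, and on its translate by $(\frac12,\frac12,\frac12)$, with spin down. Let $\phi_j=\prod_i\sqrt2\cos\pi(x^i-y_j^i)$ on the unit cube centred at $y_j$. Put $p_j=\|\one_\Omega\phi_j\|^2$ and $m=\sum_j\min(p_j,1-p_j)$. The functions $\one_\Omega\phi_j$ and $\one_{\Omega^c}\phi_j$ are mutually orthogonal. Hence the largest squared singular value of $u_0$ is $\prod_j\max(p_j,1-p_j)\le e^{-m}$, and $v$ has rank at least $\frac34e^m$.

It remains to show $m\gtrsim n^2$, and we may assume $m\le N/200$. Round each $p_j$ to $0$ or $1$. Each value occurs at least $N/200$ times. By the edge-isoperimetric inequality for the cubic grid, there are at least $cn^2$ pairs $j,k$ whose cubes overlap and whose rounded values are $1$ and $0$. For each such pair, $(1-p_j)+p_k\ge\int\min(|\phi_j|^2,|\phi_k|^2)\ge c$. Each index lies in at most eight pairs, so $m\gtrsim n^2$.
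\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Energy and transport estimates}

Define
\begin{equation}\label{eq:wdelta}
w_\delta(x)=\frac2{\sqrt\pi}\int_\delta^\infty e^{-|x|^2/s^2}\frac{ds}{s^2}=\frac{\operatorname{erf}(|x|/\delta)}{|x|},\qquad w^{\rm sr}=w_\delta-w_1 .
\end{equation}
Directly from the integral,
\begin{equation}\label{eq:wbounds}
0\le\frac1{|x|}-w_\delta\le\frac\delta{|x|^2},\qquad
\frac{\one_{|x|\le3}}{|x|+\delta}\lesssim w^{\rm sr}\le\frac{e^{-|x|^2}}{|x|},\qquad
|\nabla w^{\rm sr}|\lesssim\frac{e^{-|x|^2/2}}{|x|^2}.
\end{equation}
Cut $\phi_j$ off smoothly at distance $C\log(1/\delta)$ from $y_j$, and convolve it with a compactly supported mollifier of width $\delta$. The result $\phi_j^\delta$ satisfies $\|\phi_j^\delta-\phi_j\|\lesssim\delta$ and $\|\phi_j^\delta\|_{H^1}\lesssim1$. The creation operator of an orbital $f$ has norm $\|f\|$, so $u_0^\delta=\bigwedge_j\phi_j^\delta$ satisfies $\|u_0^\delta-u_0\|\lesssim N\delta$.

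Let $u^\delta$ solve \eqref{eq:main} with datum $u_0^\delta$ and with $w_\delta$ in place of $|x|^{-1}$. We use the multiplication operators
\[
\cC_r=\sum_{j<k}\frac{\one_{|x_j-x_k|\le r}}{|x_j-x_k|+\delta},\qquad
\cW=\min_{\pi\in\mathfrak S_N}\Big(\sum_j|x_j-y_{\pi(j)}|^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:energy}
Problem \eqref{eq:main} has a unique solution $u\in L^\infty(I_T,H^1)$, and on $I_T$
\begin{gather}
\|\nabla u^\delta\|^2+\langle u^\delta,\cC_3u^\delta\rangle\lesssim N,\qquad
\|\cW u^\delta\|\lesssim(T+\lambda)\sqrt N,\label{eq:energy}\\
\|u-u^\delta\|^2\lesssim\delta TN^2,\qquad\|u^\delta\|_{H^4}\le(NT/\delta)^C.\label{eq:reg}
\end{gather}
\end{lemma}

\begin{proof}
Let $\cU$ be the potential in \eqref{eq:ham} plus the nuclear repulsion. Let $\cU^\delta$ be the same sum with the electronic terms regularized. By \eqref{eq:wbounds} and Hardy's inequality,
\begin{equation}\label{eq:hardy}
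\|\cU f\|\lesssim N^2\|f\|_{H^1},\qquad|\cU-\cU^\delta|\lesssim\delta N(-\Delta).
\end{equation}
The Gram matrix of the $\phi_j^\delta$ is $1+O(N\delta)$ in norm, so $\|\nabla u_0^\delta\|^2\lesssim N$. Assumption~\ref{ass}(3), \eqref{eq:hardy} and $\delta\le N^{-3}$ give $\langle u_0^\delta,\cU^\delta(0)u_0^\delta\rangle\le CN$.

The form $[f,g]=\iint w_1(x-y)f(x)g(y)$ is nonnegative, since $w_1$ has Fourier transform $4\pi|k|^{-2}e^{-|k|^2/4}$. Let $\varrho$ be the sum of the unit point masses at the $x_j$, and let $\nu$ be the sum of the point masses $Z_\mu$ at the $a_\mu(t)$. Put
\[
\cU_1=\tfrac12[\varrho-\nu,\varrho-\nu],\qquad V^{\rm sr}=w^{\rm sr}*\nu,\qquad
\mathsf H=-\tfrac12\Delta+\cU_1+\sum_{j<k}w^{\rm sr}(x_j-x_k)-\sum_jV^{\rm sr}(x_j).
\]
As the nuclei are separated, $\mathsf H$ differs from $-\frac12\Delta+\cU^\delta$ by a scalar of size $O(N)$. Hardy's inequality in disjoint balls around the nuclei gives, on $\R^3$,
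\[
V^{\rm sr}\le-\tfrac14\Delta+C,\qquad|\partial_tV^{\rm sr}|\lesssim\vartheta\,(1-\Delta).
\]
In particular $\mathsf H+CN\gtrsim-\Delta+\cU_1+\cC_3+N$.

The distribution $-\partial_t\nu$ is the divergence of the measure with masses $Z_\mu\dot a_\mu$. Therefore
\[
[\partial_t\nu,\partial_t\nu]\lesssim\vartheta^2\sum_{\mu,\mu'}e^{-|a_\mu-a_{\mu'}|^2}\lesssim\vartheta^2N .
\]
By the Cauchy--Schwarz inequality, $|\partial_t\cU_1|\lesssim\vartheta(\cU_1+N)$. Thus $\partial_t\mathsf H\le C\vartheta(\mathsf H+CN)$, and Gr\"onwall's lemma proves the first bound in \eqref{eq:energy}.

The function $\cW$ is $1$-Lipschitz, so $\frac d{dt}\|\cW u^\delta\|\le\|\nabla u^\delta\|$. On the support of $u_0^\delta$ some term of the determinant is nonzero, so $\cW\lesssim\lambda\sqrt N$ there. This proves the second bound.

The energy bound holds for every smaller value $\delta'$ of $\delta$ as well. With \eqref{eq:hardy} it gives $\frac d{dt}\|u^\delta-u^{\delta'}\|^2\lesssim\delta N^2$. Hence $u^{\delta'}$ converges as $\delta'\to0$ to a solution $u\in L^\infty(I_T,H^1)$ that satisfies the first bound in \eqref{eq:reg}. Solutions in this class conserve the norm, so $u$ is unique. Finally, the derivatives of $u_0^\delta$ and $\cU^\delta$ up to order four are bounded by $(N/\delta)^C$, in $L^2$ and $L^\infty$ respectively. Differentiating the equation and using induction on the order gives the $H^4$ bound.
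\end{proof}

\subsection{Separation of the Coulomb kernel}

\begin{lemma}\label{lem:modes}
There is an explicit family of \emph{modes} $b$, each consisting of a weight $\gamma_b$, a function $\varphi_b$ and a ball $B_b$ of dyadic radius $r_b\in[\delta,L^{21}]$, such that
\[
0\le\gamma_b\lessapprox r_b^{-1},\qquad0\le\varphi_b\le\one_{B_b},\qquad\operatorname{Lip}\varphi_b\lessapprox r_b^{-1},\qquad
\sup_{x,y}\Big|w_\delta(x-y)-\sum_b\gamma_b\varphi_b(x)\varphi_b(y)\Big|\lesssim\delta .
\]
Every ball of radius $r$ meets $\lessapprox1$ of the balls $B_b$ with $r_b=r$.
\end{lemma}

\begin{proof}
Stop the integral \eqref{eq:wdelta} at $s=1/\delta$ and divide it into dyadic intervals $[s_0,2s_0]$. On the disc $|s-\frac32s_0|\le s_0$ the integrand is holomorphic and bounded by $4s_0^{-2}$, uniformly in $x$. Gauss quadrature with $\lceil\lambda^2\rceil$ nodes therefore has error $O(\delta^{-1}e^{-c\lambda^2})$, and its weights lie in $(0,s_0]$. For each node $s$, Poisson summation gives
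\[
e^{-|x-y|^2/s^2}=\big(1+O(e^{-c\lambda^2})\big)\frac8{\pi^{3/2}\lambda^3}\sum_{z\in(s/\lambda)\Z^3}e^{-2|x-z|^2/s^2}e^{-2|y-z|^2/s^2}.
\]
For $b=(s,z)$ take $\varphi_b(x)=(e^{-2|x-z|^2/s^2}-e^{-2\lambda^2})_+$, and let $r_b$ be the least dyadic number with $r_b\ge\lambda s$. All the assertions follow.
\end{proof}

\subsection{Discretization}

An \emph{edge} is a pair $e=\{x,y\}\subset\Gamma$ with $y-x\in h\{-1,1\}^3$. This diagonal stencil is convenient in Lemma~\ref{lem:trace}. Put
\[
k_e=h^{-2}\sum_s(c_{xs}-c_{ys})^*(c_{xs}-c_{ys}),\qquad n_e=n_x+n_y,\qquad Q_b=\sum_x\varphi_b(x)n_x,
\]
and
\begin{equation}\label{eq:Hh}
H_h(t)=\frac18\sum_ek_e+\cV(t),\qquad\cV(t)=\sum_xV_h(t,x)n_x+\frac12\sum_b\gamma_bQ_b^2,
\end{equation}
where $V_h(t,x)=-\sum_\mu Z_\mu w_\delta(x-a_\mu(t))-\frac12\sum_b\gamma_b\varphi_b(x)^2$. On $\cH_\Gamma$ the functions $\cC_r$ and $\cW$ are evaluated at the grid points.

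\begin{lemma}\label{lem:ref}
If $C_0$ is large enough, there is a function $\bar u(t)$, independent of $\Gamma$, with the following properties. For every finite $\Gamma\supset h\Z^3\cap B(0,R/2)$ and all $t\in I_T$, we have $\bar u(t)\in\cH_\Gamma$ and
\[
\|\bar u-u\|+\|i\partial_t\bar u-H_h\bar u\|\lesssim L^{-7},\qquad
\Big\langle\bar u,\Big(\sum_ek_e+\cC_2+\cW^2\Big)\bar u\Big\rangle\lessapprox T^2N .
\]
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto the functions that are constant on the cells of $h\Z^{3N}$. Let $\chi$ be a smooth radial cutoff on $\R^{3N}$ at scale $R$, equal to $1$ for $|x|\le R/10$ and to $0$ for $|x|\ge R/5$. Put $\bar u=P\chi u^\delta$. By \eqref{eq:L} and Lemma~\ref{lem:energy},
\[
\|u-u^\delta\|\lesssim L^{-7},\qquad\|u^\delta-\bar u\|\le L^C(R^{-1}+h),
\]
where $C$ does not depend on $C_0$.

Since $\bar u$ vanishes near the boundary of $\Gamma$, we may regard $H_h$ as an operator on $\cH$. It is a finite difference operator plus a cellwise constant potential, so it commutes with $P$. Its one-particle kinetic symbol is $h^{-2}(1-\prod_i\cos hk_i)=\frac12|k|^2+O(h^2|k|^4)$. By Lemma~\ref{lem:modes}, its potential differs from the regularized one by $O(N^2\delta+L^Ch)$. The commutator $[\Delta,\chi]u^\delta$ has norm at most $L^C/R$. The residual is therefore $O(N^2\delta+L^C(h+R^{-1}))$, and we fix $C_0$ accordingly.

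The last bound follows from \eqref{eq:energy}, because $P$ is a contraction that commutes with difference quotients and with cellwise constant functions.
\end{proof}

\section{The damped equation}\label{sec:damped}

\subsection{A random octree}

Let $\zeta(x)=\prod_i(1-|x^i|)_+$. Choose $x_*$ uniformly in $[R,2R]^3$ and $\omega_m$, $m\in\Z^3$, uniformly in $[0,1]^3$, all independently. Put
\[
\Phi(x)=x+x_*+\frac D{30}\sum_m\omega_m\,\zeta(x/D-m).
\]
The map $\Phi-\mathrm{id}$ is $\frac1{10}$-Lipschitz. The nodes of our tree are the half-open dyadic cubes $q\subset[0,4R)^3$ of side $\ell_q\ge D^2$, with
\[
\Gamma_q=h\Z^3\cap\Phi^{-1}(q).
\]
The leaves have side $D^2$ and are denoted by $\alpha$. The root set $\Gamma$ satisfies the hypothesis of Lemma~\ref{lem:ref}. The numbers of sites, nodes, relevant $\omega_m$, and modes meeting $\Gamma$ are at most $L^C$.

For dyadic $\ell\le4R$ let $d_\ell(x)=\min_i\dist(\Phi^i(x),\ell\Z)$. The shift $x_*$ ensures that
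\begin{equation}\label{eq:shift}
\PP\big(d_\ell(x)\le r\big)\lesssim r/\ell .
\end{equation}
A \emph{level} is a dyadic number $\ell\in[D^2,L]$. For each level put
\[
\kappa_\ell=\frac L\ell\in[1,D],\qquad\beta_\ell(x)=\frac1{1+\kappa_\ell d_\ell(x)},\qquad\text{and let}\quad\beta=\sum_\ell\beta_\ell .
\]
For an edge $e=\{x,y\}$ let $\beta_e=\beta(x)+\beta(y)$. By \eqref{eq:shift},
\begin{equation}\label{eq:Ebeta}
\E\,\beta(x)\lessapprox L^{-1}.
\end{equation}

Suppose that $S\subset\Gamma$ meets more than one leaf. Let $\ell(S)$ be the largest level such that $\Phi(S)$ is not contained in one dyadic cube of that side, and let $\kappa(S)=L/\ell(S)$. We say that $q$ \emph{splits} $S$ if $S$ meets both $\Gamma_q$ and $\Gamma\setminus\Gamma_q$. Then
\begin{equation}\label{eq:geo}
d_{\ell(S)}(x)\le\tfrac{11}{10}\max_{y\in S}|x-y|\quad(x\in\R^3),\qquad
\ell(S)\ge\min(\ell_q,L)\quad\text{if $q$ splits $S$}.
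\end{equation}
We apply these notions to edges and to the sets $B_b\cap\Gamma$, and write $\kappa_e$ and $\kappa_b$. Let $\cE_0$ be the set of edges inside a leaf, and $\cE_1$ the set of the other edges. A mode meeting more than one leaf is \emph{short} if $\kappa_br_b<1$, and \emph{long} otherwise. By \eqref{eq:geo},
\begin{equation}\label{eq:long}
(\kappa_br_b)^{-1}\le\min\{1,4\beta(x)\}\qquad\text{for $b$ long and $x\in B_b$}.
\end{equation}

\subsection{The damping}

The operator
\[
Y_{\alpha\ell}=\kappa_\ell^2\sum_{x\in\Gamma_\alpha,\ d_\ell(x)\le5}\beta_\ell(x)\,n_x
\]
is a weighted count of the electrons of the leaf $\alpha$ near the faces of level $\ell$. With $n_{b\alpha}=n(B_b\cap\Gamma_\alpha)$, define
\begin{equation}\label{eq:D}
\cD=\sum_{e\in\cE_0}\beta_e(k_e+n_e)+\sum_{b\text{ short}}\sum_\alpha\gamma_b\,n_{b\alpha}(n_{b\alpha}-1)+\sum_{\alpha,\ell}\big(Y_{\alpha\ell}-\lambda\kappa_\ell^2D^4\big)_+ .
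\end{equation}
Every term of $\cD$ is nonnegative and acts within one leaf. The damped generator is
\begin{equation}\label{eq:G}
G(t)=-i\Big(\frac18\sum_{e\in\cE_0}k_e+\cV(t)\Big)-\sum_{e\in\cE_1}p_ek_e-L^{-2}\cD,\qquad p_e=L^2h\kappa_e .
\end{equation}
Note that $8Np_e\le1$, $\re G\le0$, and $\|G\|+\|\partial_tG\|\le L^C$.

Let $\phi_j^h$ consist of the cell averages of $\phi_j$ within distance $C\lambda$ of $y_j$, so that $\|\phi_j^h-\phi_j\|\lesssim\delta$. Let $v$ solve
\begin{equation}\label{eq:damped}
\partial_tv=G(t)v,\qquad v(0)=v_0:=\phi_1^h\wedge\dots\wedge\phi_N^h .
\end{equation}

\begin{proposition}[Error of the damping]\label{prop:error}
$\E\sup_{t\in I_T}\|u(t)-v(t)\|^2\lessapprox T^3N/L^3$.
\end{proposition}

\begin{proof}
{\bf Step 1. A quadratic error bound.}
We have
\[
G+iH_h=\sum_{e\in\cE_1}\Big(\frac i8-p_e\Big)k_e-L^{-2}\cD .
\]
By Lemma~\ref{lem:ref}, the bounded function $\psi=v-\bar u$ satisfies
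\begin{align*}
\frac12\frac d{dt}\|\psi\|^2\le{}&\sum_{e\in\cE_1}\Big(-p_e\|k_e^{1/2}\psi\|^2+2\|k_e^{1/2}\psi\|\,\|k_e^{1/2}\bar u\|\Big)\\
&+L^{-2}\Big(-\|\cD^{1/2}\psi\|^2+\|\cD^{1/2}\psi\|\,\|\cD^{1/2}\bar u\|\Big)+CL^{-7}.
\end{align*}
Completing the squares removes $\psi$ from the right side. Since $\|\psi(0)\|\lesssim L^{-7}$,
\begin{equation}\label{eq:quad}
\sup_{I_T}\|u-v\|^2\lesssim TL^{-7}+\int_0^T\Big\langle\bar u,\Big(\sum_{e\in\cE_1}p_e^{-1}k_e+L^{-2}\cD\Big)\bar u\Big\rangle dt .
\end{equation}
The function $\bar u$ is not random, so it remains to average the coefficients.

\medskip
{\bf Step 2. Edges and short modes.}
By \eqref{eq:shift} and \eqref{eq:geo}, a given edge belongs to $\cE_1$ and has level $\ell$ with probability $O(h/\ell)$. In that case $p_e^{-1}=\ell/(L^3h)$. Hence $\E[\one_{e\in\cE_1}p_e^{-1}]\lessapprox L^{-3}$. The coefficients in the first sum of \eqref{eq:D} have mean $\lessapprox L^{-1}$ by \eqref{eq:Ebeta}, and $\sum_en_e\le8N$.

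A short mode has level $\ell>Lr_b$. So a given mode is short with probability $\lesssim\sum_{\ell>Lr_b}r_b/\ell\lesssim L^{-1}$, and only if $r_b\le1$. Moreover, Lemma~\ref{lem:modes} gives
\[
\sum_{r_b\le1}\gamma_b\,n(B_b)\big(n(B_b)-1\big)\lessapprox\cC_2 .
\]
Thus the second sum in \eqref{eq:D} has mean $\lessapprox\cC_2/L$.

\medskip
{\bf Step 3. Electrons near the faces.}
Fix a configuration $(x_j)$ and number it so that $\cW^2=\sum|x_j-y_j|^2$. Call $j$ \emph{displaced} if $|x_j-y_j|>D$. There are at most $\cW^2/D^2$ displaced electrons. By \eqref{eq:Ebeta} and $\kappa_\ell\le D$, their contribution to $\sum_{\alpha,\ell}Y_{\alpha\ell}$ has mean $\lessapprox\cW^2/L$.

Every ball of radius $D$ contains $O(D^3)$ of the other electrons. Let $\cN_\alpha$ be the number of those for which $\Phi(x_j)$ lies in $\alpha$, within distance $5$ of $\partial\alpha$. Their contribution to $Y_{\alpha\ell}$ is at most $\kappa_\ell^2\cN_\alpha$.

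Condition on $x_*$. Only the $O(D^5)$ such electrons with $x_j+x_*$ within distance $D$ of $\partial\alpha$ can be counted in $\cN_\alpha$. At every point some $\zeta(x/D-m)$ is at least $1/8$. So each $\Phi^i(x_j)$ has a density bounded by $C/D$, and $\cN_\alpha$ has conditional mean $O(D^4)$. Furthermore, $\cN_\alpha$ depends on $O(D^2)$ of the $\omega_m$, and changing one of them changes $\cN_\alpha$ by $O(D^3)$.

McDiarmid's inequality \cite{McD} states that a function of $k$ independent variables, with increments at most $d$ in each variable, exceeds its mean by $t$ with probability at most $\exp(-2t^2/(kd^2))$. It gives $\PP(\cN_\alpha>\lambda D^4)\le e^{-c\lambda^2}$. Hence the last sum in \eqref{eq:D} has mean $\lessapprox\cW^2/L+L^Ce^{-c\lambda^2}$.

\medskip
{\bf Step 4. Conclusion.}
By Steps 2 and 3 and Lemma~\ref{lem:ref}, the integrand in \eqref{eq:quad} has mean $\lessapprox T^2N/L^3$.
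\end{proof}

\section{Low-rank approximation of the damped solution}\label{sec:rank}

We call the octree \emph{regular} if
\begin{equation}\label{eq:regular}
\#\{j:d_\ell(y_j)\le r\}\le\lambda^3Nr/\ell\qquad\text{for all dyadic $\ell\in[L,4R]$ and $r\in[1,\ell]$}.
\end{equation}
There are $O(\lambda^2)$ dyadic pairs $(\ell,r)$. By \eqref{eq:shift} and Markov's inequality, the octree is regular with probability $1-O(1/\lambda)$.

\begin{proposition}[Rank bound]\label{prop:rank}
There is $n_*\lessapprox TL^2$ such that the following holds for every regular octree, every node $q$ and every $t\in I_T$. There is $v'\in\cH_\Gamma$ with
\[
\|v(t)-v'\|\le e^{-\lambda^2},\qquad\rank_qv'\le e^{n_*}.
\]
If $q$ is a leaf, $v'$ has at most $n_*$ electrons in $\Gamma_q$.
\end{proposition}

In this section $q$ is fixed, and ``split'' means split by $q$. Covering $\Phi^{-1}(\partial q)$ with balls of radius $r$ shows that
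\begin{equation}\label{eq:count}
\#\{b\text{ split}:r_b=r\}\lessapprox1+\ell_q^2/r^2 .
\end{equation}
Write $Q_b=Q_b^++Q_b^-$, where $+$ refers to $\Gamma_q$ and $-$ to its complement. For a long split mode let $\sigma_b=\Lambda_1\kappa_b$. This is the precision to which $Q_b^\pm$ will be rounded. By Lemma~\ref{lem:modes} and \eqref{eq:long}, we can choose $1\le\Lambda_1\lessapprox1$ so that every edge $e=\{x,y\}$ satisfies
\begin{equation}\label{eq:sigma}
\pi\sum_{b\text{ long, split}}\frac{|\varphi_b(x)-\varphi_b(y)|}{\sigma_b}\le\frac h{50}\min(1,\beta_e).
\end{equation}
Put $m_b^\pm=\min(\sigma_b,Q_b^\pm)$ for long split modes and $m_b^\pm=Q_b^\pm$ for short split modes. Define
\[
\cA=\sum_{e\in\cE_0}\beta_e(k_e+n_e)+\sum_{b\text{ split}}\gamma_b\big((m_b^+)^2+(m_b^-)^2\big).
\]

\subsection{Trace and coupling estimates}

\begin{lemma}[Trace inequality]\label{lem:trace}
For every leaf $\alpha$, every level $\ell$ and $h\le r\le1$,
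\[
\frac{\kappa_\ell}r\,n\big(\{x\in\Gamma_\alpha:d_\ell(x)\le3r\}\big)\lesssim Y_{\alpha\ell}+\sum_{e\subset\Gamma_\alpha}\beta_ek_e .
\]
Moreover $\sum_x\beta(x)n_x\le\cD$.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_\ell$ and $m=1/(\kappa h)$. For $x\in\Gamma_\alpha$ choose $\mathbf s\in\{-1,1\}^3$ pointing, in each coordinate, from $\Phi(x)$ towards the centre of $\alpha$. Put $x_k=x+kh\mathbf s$ for $0\le k\le m$. Each step changes $\mathbf s^i\Phi^i$ by an amount in $[0.8h,1.2h]$, so the path stays in $\Gamma_\alpha$. In particular every site lies on an edge of $\cE_0$, which proves the last assertion.

If $r\ge1/\kappa$, then $\kappa/r\le4\kappa^2\beta_\ell$ on the set in question, and we are done. Let $r<1/\kappa$. A path starting in $\{d_\ell\le3r\}$ stays in $\{d_\ell\le5/\kappa\}$, where $\beta_\ell\ge1/6$. For any function $f$,
\[
|f(x)|^2\le\frac2m\sum_{k<m}|f(x_k)|^2+2m\sum_{k<m}|f(x_{k+1})-f(x_k)|^2 .
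\]
Each $\Phi^i$ is monotone along the paths, with steps of at least $0.8h$. So each site and each edge lies on $O(r/h)$ of the paths starting in $\{d_\ell\le3r\}$. Sum over these paths and multiply by $\kappa/r$. The two sums acquire the coefficients $O(\kappa^2)$ and $O(h^{-2})$. This is the assertion for one electron, and summing over the electrons finishes the proof.
\end{proof}

The next lemma explains the definition of $\cD$. It dominates the couplings across every cut, up to the constant $L^2$.

\begin{lemma}\label{lem:dom}
There is $1\le\Lambda\lessapprox1$ such that
\[
\cA+h^{-1}\sum_{e\text{ split}}\kappa_en_e\le\Lambda\,(L^2+\cD).
\]
\end{lemma}

\begin{proof}
The first sum in $\cA$ is part of $\cD$. By \eqref{eq:geo}, all split edges and modes have level at least $\bar\ell=\min(\ell_q,L)$. Let $\cN$ be the set of leaves that meet a split edge or a split ball of radius at most $1$. We claim that
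\begin{equation}\label{eq:Ysum}
\sum_{\alpha\in\cN}\sum_{\ell\ge\bar\ell}Y_{\alpha\ell}\lessapprox L^2+\cD .
\end{equation}
If $\ell_q<L$, then $|\cN|\lesssim\ell_q^2/D^4$ and $\kappa_\ell\le L/\ell_q$. The corresponding thresholds in \eqref{eq:D} thus add up to $\lessapprox L^2$. If $\ell_q\ge L$, only $\ell=L$ occurs, and $\sum_\alpha Y_{\alpha L}\le\sum_x\beta(x)n_x\le\cD$. This proves \eqref{eq:Ysum}.

\emph{Split edges.} By \eqref{eq:geo}, their endpoints lie in $\{d_{\ell(e)}\le3h\}$. Apply Lemma~\ref{lem:trace} with $r=h$, and then \eqref{eq:Ysum}.

\emph{Modes with $r_b\le1$.} For a long mode, $\gamma_b(m_b^\pm)^2\le\gamma_b\sigma_bQ_b\lessapprox\kappa_br_b^{-1}n(B_b)$. A short mode meets at most eight leaves, so
\[
\gamma_b(m_b^\pm)^2\le8\gamma_b\sum_\alpha n_{b\alpha}(n_{b\alpha}-1)+8\gamma_bn(B_b).
\]
The first terms add up to at most $8\cD$, and the last term is again $\lessapprox\kappa_br_b^{-1}n(B_b)$. The balls of a given radius $r$ and level $\ell$ have overlap $\lessapprox1$ and lie in $\{d_\ell\le3r\}$. Apply Lemma~\ref{lem:trace} and \eqref{eq:Ysum} to each of the $O(\lambda^2)$ pairs $(r,\ell)$.

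\emph{Modes with $r_b>1$.} These are long. If $\ell_q<L$, there are $\lessapprox\ell_q^2$ of them by \eqref{eq:count}, and each contributes at most $2\gamma_b\sigma_b^2\lessapprox L^2/\ell_q^2$. If $\ell_q\ge L$, then $\kappa_b=1$. In that case \eqref{eq:long} gives $\sum_b\gamma_b\sigma_bQ_b\lessapprox\sum_x\beta(x)n_x\le\cD$.
\end{proof}

\subsection{Rounded charges}\label{sec:registers}

We enlarge the Hilbert space by registers that hold rounded values of $Q_b^\pm/\sigma_b$. They are used only in the proof, not in the algorithm.

Let $|0\rangle,\dots,|N\rangle$ be the standard basis of $\C^{N+1}$. Let $O_k(\phi)$ be the rotation through the angle $\phi$ from $|k\rangle$ towards $|k+1\rangle$. Define unitaries $\Theta(s)$, $0\le s\le N$, by
\[
\Theta(0)=1,\qquad\Theta(k+t)=O_k\big(\pi(t-\tfrac12)_+\big)\,\Theta(k)\qquad(k=0,\dots,N-1,\ 0\le t\le1).
\]
Then $\Theta(k)|0\rangle=|k\rangle$, and:
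\begin{itemize}
\item[(a)] $\|\Theta(s)\Theta(s')^*-1\|\le\pi|s-s'|$;
\item[(b)] if $|s-s'|\le1$, then $\langle\xi'|\Theta(s)\Theta(s')^*|\xi\rangle=0$ for $|\xi-\xi'|>2$;
\item[(c)] if $\langle\xi|\Theta(s)|0\rangle\ne0$, then $|s-\xi|\le\min(1,s)$.
\end{itemize}

Attach two copies of $\C^{N+1}$, with basis labels $\xi_b^\pm$, to every long split mode. Let $\widetilde\cH$ be the tensor product of $\cH_\Gamma$ with all these registers. The $Q_b^\pm$ commute, so
\[
U=\prod_{b,\pm}\Theta_{b,\pm}(Q_b^\pm/\sigma_b),\qquad J\psi=U(\psi\otimes|0\rangle)
\]
define a unitary $U$ on $\widetilde\cH$ and an isometry $J:\cH_\Gamma\to\widetilde\cH$. Here $\Theta_{b,\pm}$ acts on the register $(b,\pm)$.

A \emph{sector} is a joint eigenspace of $n(\Gamma_q)$ and all the $\xi_b^\pm$. A \emph{simple} vector is a vector $\psi^+\otimes\psi^-\otimes|\xi\rangle$ lying in a sector. An operator is \emph{local} if it preserves each sector and has the form $B^+\otimes1+1\otimes B^-$ there. The exponential of a local operator maps simple vectors to simple vectors. The operator $k_e$ is local if $e$ is not split, because $\Gamma_q$ is an interval and the Jordan--Wigner sign $(-1)^{n(\Gamma_q)}$ is constant on each sector. Thus $\cD$ and $\cA$ are local. Finally,
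\begin{equation}\label{eq:J}
J\psi=\sum_\xi\chi_\xi^+\chi_\xi^-\psi\otimes|\xi\rangle,
\end{equation}
where $\chi_\xi^\pm$ is a function of the occupation numbers on the side $\pm$. So $J^*$ maps a simple vector to a vector of $\rank_q$ at most one.

\begin{lemma}\label{lem:edges}
Let $\widetilde k_e=Uk_eU^*$. Then $0\le\widetilde k_e\le2h^{-2}n_e$. The operator $\widetilde k_e$ maps a simple vector to a sum of at most $\exp(C\lambda^C)$ simple vectors, changing $n(\Gamma_q)$ by at most one. If $e$ is not split, then $X_e=\widetilde k_e-k_e$ satisfies
\begin{equation}\label{eq:Xe}
\pm X_e\le\tfrac1{25}\min(1,\beta_e)\,(k_e+n_e).
\end{equation}
\end{lemma}

\begin{proof}
The first bound holds for $k_e$, and $U$ commutes with $n_e$. Let $e=\{x,y\}$. For an occupation pattern $\mathbf n$, let $U(\mathbf n)$ be the action of $U$ on the registers. Let $\mathsf T_e$ be the unitary that acts on an $(N-1)$-electron pattern $\mathbf n$ by $U(\mathbf n+\one_x)U(\mathbf n+\one_y)^*$. Then
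\[
\widetilde k_e=h^{-2}\sum_s(c_{xs}-\mathsf T_ec_{ys})^*(c_{xs}-\mathsf T_ec_{ys}).
\]
The operator $\mathsf T_e$ acts only on the $\lessapprox1$ registers whose balls meet $e$. By (b) it changes each of them by at most $2$. Each matrix element $\langle\xi'|\mathsf T_e|\xi\rangle$ is a product of a function of the $+$ side and a function of the $-$ side. The $c_{xs}$ are product operators as well, and the second assertion follows.

If $e$ is not split, (a) and \eqref{eq:sigma} give $\|\mathsf T_e-1\|\le h\epsilon$ with $\epsilon=\frac1{50}\min(1,\beta_e)$. Expanding the square yields $\pm X_e\le\epsilon(k_e+n_y)+\epsilon^2n_y$, which implies \eqref{eq:Xe}.
\end{proof}

For a long split mode, let $P_b^\pm$ be the value $Q_b^\pm-\sigma_b\xi_b^\pm$ clipped to the interval $[-m_b^\pm,m_b^\pm]$. By (c), the clipping has no effect on the range of $J$. On that range, therefore,
\begin{equation}\label{eq:QQ}
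Q_b^+Q_b^-=P_b^+P_b^-+\big(\sigma_b\xi_b^+Q_b^-+\sigma_b\xi_b^-Q_b^+-\sigma_b^2\xi_b^+\xi_b^-\big).
\end{equation}
The operator in parentheses is local. For a short split mode put $P_b^\pm=Q_b^\pm$.

Define $\widetilde G(t)$ on $\widetilde\cH$ from \eqref{eq:G} by two substitutions. Replace every $k_e$ by $\widetilde k_e$, also inside $\cD$. For each long split mode, replace the cross term $Q_b^+Q_b^-$ in $\cV$ by the right side of \eqref{eq:QQ}. Then
\begin{equation}\label{eq:intertwine}
\widetilde GJ=JG,\qquad\re\widetilde G=U(\re G)U^*\le0 .
\end{equation}
Let $\cE_1'$ be the set of edges in $\cE_1$ that are not split. Collecting the local terms in an operator $G_0(t)$, we obtain
\begin{equation}\label{eq:decomp}
\widetilde G=G_0-iX_1-X_2-L^2h\sum_{e\text{ split}}\kappa_e\widetilde k_e,\qquad
\re G_0=-L^{-2}\cD-\sum_{e\in\cE_1'}p_ek_e,
\end{equation}
where
\[
X_1=\frac18\sum_{e\in\cE_0}X_e+\sum_{b\text{ split}}\gamma_bP_b^+P_b^-,\qquad
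X_2=L^{-2}\sum_{e\in\cE_0}\beta_eX_e+\sum_{e\in\cE_1'}p_eX_e .
\]
Both operators are self-adjoint. By \eqref{eq:Xe}, $|P_b^\pm|\le m_b^\pm$ and $\sum p_en_e\le1$,
\begin{equation}\label{eq:X12}
\pm X_1\le\cA,\qquad\pm6X_2\le\tfrac14(1-\re G_0).
\end{equation}

\subsection{An analytic family}

Let
\[
\eta=\frac1{12\Lambda L^2},\qquad\rho=\frac{L^2-1}{L^2+1},\qquad f(z)=1-(1-z)^2,\qquad g(z)=\frac{1+\rho z}{1-\rho z},
\]
and define
\begin{equation}\label{eq:family}
\begin{split}
\widetilde G(t,z)={}&G_0(t)-f(z)(iX_1+X_2)-3(1-z)\cA\\
&-h\sum_{e\text{ split}}\kappa_e\Big(g(z)\widetilde k_e+(1-z)\big(2h^{-2}n_e-\widetilde k_e\big)\Big).
\end{split}
\end{equation}

\begin{lemma}\label{lem:family}
We have $\widetilde G(t,1)=\widetilde G(t)$, and $\widetilde G(t,0)$ is local. The family is holomorphic near the disc $|z|\le1+\eta$, and on this disc
\[
\re\widetilde G(t,z)\le2,\qquad\|\widetilde G(t,z)\|+\|\partial_t\widetilde G(t,z)\|\le L^C .
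\]
\end{lemma}

\begin{proof}
Since $f(1)=1$ and $g(1)=L^2$, the first identity is \eqref{eq:decomp}. Since $f(0)=0$ and $g(0)=1$, the terms $\widetilde k_e$ cancel at $z=0$, and only local terms remain. On the disc we have $|\rho z|\le1-L^{-2}$. Hence $\re g\ge0$ and $|g|\le2L^2$, and the norm bounds follow.

Write $1-z=s+is'$. Then $s\ge-\eta$ and $|s'|\le3/2$, so
\[
|f(z)|\le6,\qquad|\im f(z)|=2|ss'|\le3s+6\eta .
\]
By \eqref{eq:X12} and \eqref{eq:decomp},
\[
\re\big(G_0-fX_2\big)\le\tfrac14-\tfrac34L^{-2}\cD,\qquad
\re\big(-ifX_1-3(1-z)\cA\big)\le6\eta\cA .
\]
By Lemma~\ref{lem:edges}, the real part of the second line of \eqref{eq:family} is at most $2\eta h^{-1}\sum_{e\text{ split}}\kappa_en_e$. Lemma~\ref{lem:dom} now gives
\[
\re\widetilde G(t,z)\le\tfrac14-\tfrac34L^{-2}\cD+6\eta\Lambda(L^2+\cD)\le2.\qedhere
\]
\end{proof}

\subsection{Counting simple vectors}

\begin{lemma}\label{lem:initial}
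Let the octree be regular. Then $q$ splits the supports of $\lessapprox L^2$ of the orbitals $\phi_j^h$, and $Jv_0$ is a sum of at most $\exp(C\lambda^CL^2)$ simple vectors. If $q$ is a leaf, each of these vectors has $n(\Gamma_q)\lesssim L^2$.
\end{lemma}

\begin{proof}
The centre of a split orbital lies within distance $C\lambda$ of $\Phi^{-1}(\partial q)$. If $\ell_q<L$, there are $\lessapprox\ell_q^2$ such centres by Assumption~\ref{ass}(2). If $\ell_q\ge L$, there are $\lessapprox N/\ell_q\le L^2$ of them by \eqref{eq:regular}. Write each split orbital as the sum of its two parts. This expresses $v_0$ as a sum of $\exp(C\lambda^CL^2)$ product vectors, each with a definite value of $n(\Gamma_q)$. For a leaf this value is $O(D^6)=O(L^2)$.

Call a long split mode \emph{active} if its ball meets the support of some $\phi_j^h$. In $Jv_0$ the registers of all other modes are $0$. By \eqref{eq:J} it suffices to show that there are $\lessapprox L^2$ active modes.

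If $\ell_q<L$, a long split mode has $r_b\ge1/\kappa_b\ge\ell_q/L$, and \eqref{eq:count} applies. Let $\ell_q\ge L$, so that $r_b\ge1$. A centre whose orbital meets a split ball of radius $r$ has $d_{\ell_q}(y_j)\lesssim\lambda r$, and each orbital meets $\lessapprox1$ balls of this radius. By \eqref{eq:count} and \eqref{eq:regular}, the number of active modes of radius $r$ is
\[
\lessapprox\min\Big(1+\frac{\ell_q^2}{r^2},\ \frac{Nr}{\ell_q}\Big)\le1+N^{2/3}\lesssim L^2 .
\]
There are $O(\lambda)$ radii, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Let $m=\lceil Te^{2\lambda^2}\rceil$, $\tau=t/m$ and $t_j=j\tau$. Put
\[
F_j(z)=e^{\tau\widetilde G(t_j,0)}\Big(1+\tau\big(\widetilde G(t_j,z)-\widetilde G(t_j,0)\big)\Big),\qquad
\Psi(z)=F_{m-1}(z)\cdots F_0(z)Jv_0=\sum_{k\ge0}\Psi_kz^k .
\]
For $|z|\le1+\eta$, Lemma~\ref{lem:family} gives $F_j(z)=1+\tau\widetilde G(t_j,z)+O(\tau^2L^C)$ and $\|F_j(z)\|\le1+2\tau+\tau^2L^C$. Thus $\|\Psi(z)\|\lesssim e^{2T}$. By Cauchy's estimate,
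\[
\|\Psi_k\|\lesssim e^{2T}(1+\eta)^{-k}.
\]
At $z=1$ the evolution is contractive, and \eqref{eq:intertwine} gives $\|\Psi(1)-Jv(t)\|\le T\tau L^C$. Therefore
\[
v'=J^*\sum_{k\le K}\Psi_k,\qquad K=\lceil4\eta^{-1}T\lambda^2\rceil\lessapprox TL^2,
\]
satisfies $\|v(t)-v'\|\le e^{-\lambda^2}$.

The vector $\Psi_k$ is a sum of at most $m^k$ terms. Each term is obtained from $Jv_0$ by applying exponentials of local operators and at most $k$ Taylor coefficients of $\tau(\widetilde G(t_j,z)-\widetilde G(t_j,0))$. Each such coefficient is a linear combination of at most $L^C$ operators, each of which is local, or equal to some $\widetilde k_e$, or equal to some $P_b^+P_b^-$. By Lemma~\ref{lem:edges}, a coefficient maps a simple vector to a sum of $\exp(C\lambda^C)$ simple vectors and changes $n(\Gamma_q)$ by at most one.

With Lemma~\ref{lem:initial}, $\sum_{k\le K}\Psi_k$ is thus a sum of $\exp(C\lambda^C(L^2+K))$ simple vectors. If $q$ is a leaf, each of them has $n(\Gamma_q)\le CL^2+K$. Applying $J^*$ completes the proof.
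\end{proof}

\section{Justification of the algorithm}\label{sec:scheme}

For a node $q$ and $\theta>0$, let $\cS_q$ replace each singular value $\sigma$ of a vector in $\cF(\Gamma_q)\otimes\cF(\Gamma\setminus\Gamma_q)$ by $(\sigma-\theta)_+$. The following properties are essentially contained in \cite{BS}.

\begin{lemma}\label{lem:soft}
The map $\cS_q$ is $1$-Lipschitz, and $\rank_q\cS_q\psi\le\|\psi\|^2/\theta^2$. If $\rank_q\psi'\le r$, then
\[
\|\cS_q\psi-\psi\|\le\|\psi-\psi'\|+\theta\sqrt r .
\]
The map $\cS_q$ does not increase the rank at any node. It preserves $\cH_\Gamma$ and every upper bound on the number of electrons in a leaf.
\end{lemma}

\begin{proof}
The map $\cS_q$ is the proximal map of $\theta$ times the trace norm, so it is $1$-Lipschitz. The rank bound is clear. The error bound follows from $\|\cS_q\psi-\psi\|^2=\sum_i\min(\sigma_i,\theta)^2$.

We can write $\cS_q\psi=(B^+\otimes1)\psi=(1\otimes B^-)\psi$ with operators $B^\pm$ depending on $\psi$. Two nodes are nested or disjoint, so one of $B^\pm$ acts on a single side of any other cut. Likewise, one of them acts outside any given leaf. This proves the assertions on ranks and leaves. Finally, $\cS_q$ commutes with multiplication by phases and with the product unitaries $e^{i\phi\,n(\Gamma)}$, so it preserves the total number of electrons.
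\end{proof}

Let $\Pi_\alpha$ be the orthogonal projection onto $\{n(\Gamma_\alpha)\le n_*\}$. Let $\cS$ be the map that first applies all the $\Pi_\alpha$ and then all the $\cS_q$, in any order. The algorithm is as follows.
\begin{enumerate}
\item Draw the octree. Stop with failure if \eqref{eq:regular} does not hold.
\item Form $v_0$ by applying the creation operators of the $\phi_j^h$ one at a time, reducing to the exact ranks after each of them.
\item With $\theta=e^{-\lambda^2-n_*/2}$, $\tau=T/\lceil Te^{\lambda^2/2}\rceil$ and $t_m=m\tau$, compute
\begin{equation}\label{eq:scheme}
v_{m+1}=\cS\big(v_m+\tau G(t_m)v_m\big).
\end{equation}
Return $\widetilde u(t)=v_m$ for $t_m\le t<t_{m+1}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:main}]
{\bf Step 1. Error of the time stepping.}
Let the octree be regular. The map $\cS$ is a composition of at most $L^C$ maps, each $1$-Lipschitz. So $\|\cS\psi-\psi\|$ is at most the sum of the distances by which the individual maps move $\psi$. For $\psi=v(t)$, each of these distances is at most $2e^{-\lambda^2}$, by Proposition~\ref{prop:rank} and Lemma~\ref{lem:soft}. Since $\re G\le0$, we also have $\|1+\tau G\|\le1+\tau^2L^C$. Therefore
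\[
\|v_{m+1}-v(t_{m+1})\|\le(1+\tau^2L^C)\|v_m-v(t_m)\|+L^C\big(\tau^2+e^{-\lambda^2}\big).
\]
Summing over the steps gives
\begin{equation}\label{eq:steperr}
\sup_{I_T}\|\widetilde u-v\|\le TL^Ce^{-\lambda^2/2}\le L^{-7}.
\end{equation}

\medskip
{\bf Step 2. Cost.}
By the proof of Lemma~\ref{lem:initial}, all partial products in (2) have ranks at most $\exp(C\lambda^CL^2)$ and $O(L^2)$ electrons per leaf. By Lemma~\ref{lem:soft}, the iterates \eqref{eq:scheme} have ranks $O(\theta^{-2})$ and at most $n_*$ electrons per leaf. Each creation operator, and each $G(t_m)$, is a sum of at most $L^C$ explicit tensor products of leaf operators. There are $O(Te^{\lambda^2/2})$ time steps. By Section~\ref{sec:spaces}, the total cost is at most
\begin{equation}\label{eq:costL}
\exp\big(C\lambda^C\,TL^2\big).
\end{equation}

\medskip
{\bf Step 3. Conclusion.}
The octree is regular with probability at least $7/8$. By Proposition~\ref{prop:error}, Markov's inequality and \eqref{eq:steperr}, with probability at least $3/4$ the algorithm does not fail and
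\[
\sup_{I_T}\|u-\widetilde u\|^2\le C\lambda^C\,T^3N/L^3 .
\]
Let $L$ be the least admissible power of $8$ for which the right side is at most $\eps^2$. Then $L^3\lesssim T^3N\eps^{-2}\log^C(NT/\eps)$, and \eqref{eq:costL} becomes \eqref{eq:cost}.
\end{proof}

\end{document}
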